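\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\Sp{\boldsymbol{S}}
\def\GG{\mathfrak{G}}
\def\PP{\mathcal{P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\title{The Hopf link as the minimizer of conformal capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two disjoint Jordan curves in $\Sp^3$ with non-zero linking number have conformal capacity at least $16\pi^3/\Gamma(\frac14)^4$, with equality only for M\"obius images of the standard Hopf link. This proves a conjecture of Gehring, Martin and Palka for all such links. The same method shows, in every dimension, that the Hopf link minimizes the de Sitter volume of the set of spheres that meet both components.
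\end{abstract}

\section{Introduction}
Two linked closed curves in $\RR^3$ that stay at distance $1$ from each other both have length at least $2\pi$, and the best configuration is a pair of round circles. This is the answer to a classical problem of Gehring (see \cite{CFKSW}).

In conformal geometry neither length nor distance is available. A curve still has local invariants, such as the conformal arc-length, which Langevin and O'Hara \cite{LO2} recovered from the geometry of the spaces of circles and spheres. But local invariants do not see linking: the conformal arc-length vanishes on every pair of round circles. One is led to global invariants, and to the question of which link is the best for them. The standard Hopf link
\[\{(z_1,0):|z_1|=1\}\cup\{(0,z_2):|z_2|=1\}\subset\Sp^3\subset\mathbb{C}^2\]
is known to be the answer for the zone modulus (Langevin and Moniot \cite{LM,Mo}) and for the M\"obius cross energy (Agol, Marques and Neves \cite{AMN}). Our subject is an older invariant, which is basic in the theory of quasiconformal maps.

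\begin{definition}
The {\em conformal capacity} of two disjoint compact sets $K_1,K_2$ in $\Sp^3$ is
\[\capa(K_1,K_2)=\inf\int_{\Sp^3}|\nabla u|^3\,d\vol,\]
where $u:\Sp^3\to[0,1]$ is smooth, equal to $0$ near $K_1$ and to $1$ near $K_2$. It is invariant under M\"obius transformations.
\end{definition}

Non-sharp lower bounds in terms of the topology of a link were given by Freedman and He \cite{FH}. Gehring, Martin and Palka \cite{GMP} conjectured that the Hopf link has the least capacity among all pairs of linked curves. The strongest result we know of is due to Guerra and Prywes:

\begin{theorem}[\cite{GP}, Theorem 1.2]
If two linked curves are separated by a M\"obius image of the Clifford torus, then their capacity is at least that of the Hopf link.
\end{theorem}

Our main theorem (Theorem \ref{thm_main}) states that {\em any two disjoint Jordan curves with non-zero linking number satisfy
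\[\capa(K_1,K_2)\ge\frac{16\pi^3}{\Gamma(\frac14)^4}=2.87\ldots,\]
with equality only for M\"obius images of the Hopf link.} Nothing is assumed about the position, the regularity or the knot types of the curves. The linking number is essential to our proof. Non-split links with linking number $0$, such as the Whitehead link, are not covered.

We also consider the volume, in de Sitter space, of the set of spheres that meet both components of a link. For two interlaced pairs of points on a circle, Langevin and O'Hara \cite{LO1} showed that this volume is least at the vertices of a square. We prove the corresponding statement for linked spheres in $\Sp^n$, $n\ge3$ (Theorem \ref{thm_spheres}).

Both results come from one normalization (Theorem \ref{thm_balanced}). After a M\"obius transformation, the volume of the sphere decomposes into weighted geodesic segments issuing from $K_1$, and also into segments issuing from $K_2$, with the same weights as for the Hopf link. The proof builds on Gromov's proof of his waist theorem \cite{Gr} (see also \cite{Me,KV}), from which we take the partition into thin convex pieces with centers on a given set. Decompositions into segments go back to Gromov and Milman \cite{GM}. Fixing a M\"obius transformation by a degree argument is an idea of Hersch \cite{He}, and the linking number plays the role of such a degree in \cite{AMN}.

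The plan is the following. Section \ref{sec_prelim} fixes the setting. In section \ref{sec_centers} we define centers of measures, and in section \ref{sec_partitions} we study a space of partitions of the sphere. These two sections are independent of each other, apart from Definition \ref{def_thin}, and are combined in section \ref{sec_balanced} to give the normalization. The main theorem is proved in section \ref{sec_capacity}. The last section deals with the set of spheres.

Throughout, $p,q\ge1$ and $n=p+q+1$; for the main theorem one may take $p=q=1$. We write $B$ for the closed unit ball of $\RR^{n+1}$, $d$ for the distance on $\Sp^n=\partial B$, and $\lambda$ for the uniform probability measure on $\Sp^n$. The compact space of probability measures on $\Sp^n$, with a fixed metric for the weak topology, is denoted by $\PP$.

\section{Links, M\"obius transformations and needles}\label{sec_prelim}
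\subsection{Equations of a link}
A {\em link} is a pair $(K_1,K_2)$ of disjoint subsets of $\Sp^n$ homeomorphic to $\Sp^p$ and $\Sp^q$. The {\em Hopf link} consists of the unit spheres of $\RR^{p+1}\times0$ and $0\times\RR^{q+1}$.

\begin{lemma}\label{lem_F}
There is a continuous map $F=(F_1,F_2):B\to\RR^{q+1}\times\RR^{p+1}$ such that $F_i^{-1}(0)\cap\Sp^n=K_i$ and $F:\Sp^n\to\RR^{n+1}\setminus\{0\}$ has degree $\pm\lk(K_1,K_2)$.
\end{lemma}
\begin{proof}
Put $U_i=\Sp^n\setminus K_i$. By Alexander duality $U_1$ has the cohomology of $\Sp^q$, for any group of coefficients. By obstruction theory a generator $\alpha_1$ of $H^q(U_1;\ZZ)$ is therefore induced by a map $\phi_1:U_1\to\Sp^q$. In the same way we obtain $\alpha_2$ and $\phi_2:U_2\to\Sp^p$. Put $F_i=d(\cdot,K_i)\,\phi_i$ on $U_i$ and $F_i=0$ on $K_i$, and extend it continuously to $B$.

Up to sign, the linking number is the image of $\alpha_1\cup\alpha_2$ under the Mayer--Vietoris map $H^{n-1}(U_1\cap U_2)\to H^n(\Sp^n)=\ZZ$. This image is the pull-back by $F$ of the analogous class for the cover of $(\RR^{q+1}\times\RR^{p+1})\setminus\{0\}$ by $\{y_1\ne0\}$ and $\{y_2\ne0\}$. The latter class is a generator.
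\end{proof}

\subsection{A family of M\"obius transformations}
For $o,x\in B$ put
\begin{equation}\label{f_g}
g_o(x)=\frac{(1-|o|^2)\,x+(1+2\,o\cdot x+|x|^2)\,o}{1+2\,o\cdot x+|o|^2|x|^2}.
\end{equation}
This is defined and continuous on $B\times B$ except where $|o|=1$ and $x=-o$. If $|o|<1$, then $g_o$ is a M\"obius transformation preserving $B$ and $\Sp^n$. If $|o|=1$, then $g_o(x)=o$ for all $x\ne-o$.

\subsection{Needles}
For the Hopf link, the geodesic segments of length $\pi/2$ from $K_1$ to $K_2$ fill the sphere, and along them the volume has density proportional to $\cos^pt\,\sin^qt$. We take these segments as a model and allow them to stop early.

\begin{definition}
Let $x,v$ be orthogonal unit vectors and $0<T\le\pi/2$. The {\em $p$-needle} from $x$ with direction $v$ and length $T$ is the image, under $t\mapsto x\cos t+v\sin t$, of the probability measure on $[0,T]$ proportional to $\cos^pt\,\sin^qt\,dt$. The needle of length $0$ is the Dirac mass at $x$.

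For a compact set $K\subset\Sp^n$, let $\mathcal N_p(K)\subset\PP$ be the set of averages of $p$-needles with respect to probability measures on the set of triples $(x,v,T)$ with $x\in K$. We say that $K$ is {\em $p$-balanced} if $\lambda\in\mathcal N_p(K)$.
\end{definition}

The set of triples is compact and the needle depends continuously on the triple. Hence $\mathcal N_p(K)$ is compact and convex, so an average of measures in $\mathcal N_p(K)$ is again in $\mathcal N_p(K)$. Exchanging $p$ and $q$ defines $q$-balanced sets.

\section{Centers of measures on the sphere}\label{sec_centers}
Gromov takes as the center of a thin convex piece the point where it is thickest. We replace this with a differential inequality, whose solutions form a convex set.

\subsection{Centers and needles}
For $\mu\in\PP$ let $\hat\mu$ be the measure $r^n\,dr\,d\mu(\omega)$ on $\RR^{n+1}$, in polar coordinates $z=r\omega$. Put $\kappa(s)=1/s$ for $s>0$ and $\kappa(s)=+\infty$ for $s\le0$, with the convention $0\cdot\infty=0$.

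\begin{definition}
A point $x\in B$ is a {\em center} of $\mu$ if
\begin{equation}\label{f_center}
p\int\varphi(z)\,\kappa(z\cdot x)\,d\hat\mu(z)\le-\int x\cdot\nabla\varphi\;d\hat\mu
\end{equation}
for every non-negative $\varphi\in C^1_c(\RR^{n+1})$. The set of centers of $\mu$, which may be empty, is denoted by $Z(\mu)$.
\end{definition}

\begin{lemma}\label{lem_center}
\begin{enumerate}
\item Each $Z(\mu)$ is convex, and $\{(\mu,x):x\in Z(\mu)\}$ is compact.
\item If $x\in Z(\mu)$, then $\mu$ is concentrated on $\{\omega\cdot x>0\}$, and $x/|x|\in Z(\mu)$.
\item If $x\in Z(\mu)$ and $|x|=1$, then $\mu\in\mathcal N_p(\{x\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The function $\kappa$ is convex, and is the increasing limit of the continuous functions $\min(\kappa,j)$. So the left side of (\ref{f_center}) is convex in $x$ and lower semicontinuous in $(\mu,x)$. The right side is linear in $x$ and continuous in $(\mu,x)$.

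(2) The first claim holds because the left side is finite. In particular $x\ne0$. Replacing $x$ by $x/|x|$ multiplies the left side by $|x|\le1$, and divides the non-negative right side by $|x|$.

(3) Write $z=r(x\cos t+v\sin t)$, with $v$ in the unit sphere $\Sp^{n-1}$ of $x^\perp$. Apart from a possible atom at $x$, which is a needle of length $0$, we have $\mu=\cos^pt\,\sin^qt\cdot\nu$ for a Radon measure $\nu$ on $(0,\frac\pi2)\times\Sp^{n-1}$. Take
\[\varphi=(r\cos t)^{-p}(r\sin t)^{-q}\,\chi(r)\,\eta(t,v),\]
where $\chi,\eta\ge0$ are smooth and compactly supported in $r>0$ and $0<t<\frac\pi2$. The operator $x\cdot\nabla=\cos t\,\partial_r-r^{-1}\sin t\,\partial_t$ sends $r\cos t$ to $1$ and $r\sin t$ to $0$. Since $n-p-q=1$, inequality (\ref{f_center}) becomes
\[0\le\iint\big(-r\chi'\eta\cos t+\chi\,\partial_t\eta\,\sin t\big)\,dr\,d\nu
=\int\chi\,dr\int\partial_t(\eta\sin t)\,d\nu.\]
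Thus $\partial_t\nu\le0$ as a distribution. It follows that $\nu=\nu_t\,dt$ for a non-increasing family of measures $\nu_t$ on $\Sp^{n-1}$. We may write $\nu_t(A)=\beta\big((t,\frac\pi2]\times A\big)$ for a positive measure $\beta$ on the set of pairs $(T,v)$. By Fubini's theorem $\mu$ is an average of needles from $x$.
\end{proof}

\subsection{Thin cones}
By a {\em cone} we mean a closed convex cone $C\subset\RR^{n+1}$ with vertex $0$. We write $\lambda(C)$ for $\lambda(C\cap\Sp^n)$. If it is positive, $\lambda_C\in\PP$ denotes the normalized restriction of $\lambda$ to $C$.

\begin{definition}\label{def_thin}
A cone $C$ with $\lambda(C)>0$ is {\em $\delta$-thin} if $C\cap B$ lies within distance $\delta$ of a linear subspace of dimension $q+2$.
\end{definition}

Let $\mathcal M\subset\PP$ be the set of measures that have a center. It is compact by Lemma \ref{lem_center}.

\begin{lemma}\label{lem_thin}
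For every neighborhood $U$ of $\mathcal M$ there is $\delta>0$ such that $\lambda_C\in U$ for all $\delta$-thin cones $C$.
\end{lemma}
\begin{proof}
Let $\delta<1$, let $E$ be the subspace in the definition, and let $\pr$ be the orthogonal projection to $E$. The image under $\pr$ of the Lebesgue measure of $C$ is a multiple of $\hat\mu$, where $\mu$ is the normalized image of $|\pr\omega|^{-n-1}d\lambda_C(\omega)$ under $\omega\mapsto\pr\omega/|\pr\omega|$. Since $|\omega-\pr\omega|\le\delta$, the distance between $\mu$ and $\lambda_C$ tends to $0$ with $\delta$, uniformly in $C$. So it suffices to show that $\mu$ has a center.

The fibers of $\pr$ have dimension $p$. Up to a constant, $\hat\mu=g^p\,dz$ on $E$, where $g(z)^p$ is the volume of $C\cap\pr^{-1}(z)$. The function $g$ is finite, upper semicontinuous and homogeneous of degree $1$. By the Brunn--Minkowski inequality it is concave, hence superadditive, on $\pr C$. Let $\rho x$, with $\rho>0$ and $|x|=1$, be the point of the closed convex set $\{g\ge1\}$ nearest to $0$.

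If $g(z)>0$, then $z/g(z)$ belongs to this set, so $z\cdot x\ge\rho\,g(z)$. Therefore $g(x)\ge1/\rho\ge g(z)/(z\cdot x)$, and for $s>0$
\[g(z+sx)^p\ge\big(g(z)+s\,g(x)\big)^p\ge g(z)^p\big(1+ps\,\kappa(z\cdot x)\big).\]
Multiplying by $\varphi\ge0$ and integrating over $E$, we obtain
\[\int\frac{\varphi(z-sx)-\varphi(z)}{s}\,g(z)^p\,dz\ge p\int\varphi(z)\,\kappa(z\cdot x)\,g(z)^p\,dz.\]
Letting $s\to0$ gives (\ref{f_center}).
\end{proof}

Let $\mathcal Z\subset\PP\times B$ be the compact set of pairs $(\mu,x)$ with $x\in Z(\mu)$ and $|x|=1$.

\begin{proposition}\label{prop_selection}
For every $\eps>0$ there are $\delta>0$ and a continuous map $c:\PP\to\operatorname{Int}B$ such that $(\lambda_C,c(\lambda_C))$ lies within distance $\eps$ of $\mathcal Z$ for every $\delta$-thin cone $C$.
\end{proposition}
\begin{proof}
We use Cellina's approximate selection argument \cite{Ce}. Let $0<\eta<1$. By Lemma \ref{lem_center} (1), each $\mu\in\mathcal M$ has a radius $0<r_\mu<\eta$ such that all centers of measures within $2r_\mu$ of $\mu$ lie within $\eta$ of $Z(\mu)$. Cover $\mathcal M$ by finitely many open balls of radii $r_{\mu_j}$ about points $\mu_j\in\mathcal M$. Choose $x_j\in Z(\mu_j)$, and continuous functions $\chi_j\ge0$ supported in these balls, whose sum is at most $1$ and equals $1$ on a neighborhood $U$ of $\mathcal M$. Put $b=\sum\chi_jx_j$.

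Let $\mu\in U$. Among the indices $j$ with $\chi_j(\mu)>0$, let $k$ be one with the largest radius. All the corresponding $\mu_j$ lie within $2r_{\mu_k}$ of $\mu_k$. Since $Z(\mu_k)$ is convex, $b(\mu)$ lies within $\eta$ of $Z(\mu_k)$. Also $\mu$ lies within $\eta$ of $\mu_k$.

By compactness, the norms of all centers are at least some $b_0>0$. The map $x\mapsto x/\max(|x|,b_0)$ is uniformly continuous and sends centers to unit centers. Hence, if $\eta$ is small, we may take $c=(1-\eta)\,b/\max(|b|,b_0)$, with $\delta$ given by Lemma \ref{lem_thin}.
\end{proof}

\section{A space of partitions into cones}\label{sec_partitions}
Fix a prime $\ell$ and put $k=q+3$, so that $k\le n+1$. For $\ell=2$ the construction below is essentially that of \cite{Gr}. Odd primes are needed for even linking numbers. To handle them we parametrize partitions by configuration spaces, as in \cite{KHA}.

\subsection{Iterated fans}
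Let $X_1$ be the space of $\ell$-tuples $(v_1,\dots,v_\ell)$ of distinct points of $\RR^k$. Such a tuple, together with a coordinate projection $\pr:\RR^{n+1}\to\RR^k$, cuts $\RR^{n+1}$ into the $\ell$ cones
\[\{z:v_i\cdot\pr z\ge v_j\cdot\pr z\ \text{ for all }j\}\qquad(1\le i\le\ell),\]
which overlap in sets of measure zero. Fix a sequence $\pr_1,\pr_2,\dots$ running periodically through all the coordinate projections. Cut $\RR^{n+1}$ using $\pr_1$. Then cut each piece using $\pr_2$ and a tuple of its own, and continue for $h$ steps. The choices form the manifold
\[X_h=X_1\times(X_{h-1})^\ell.\]
A point $\xi\in X_h$ gives $\ell^h$ cones $C_i(\xi)$, some possibly of measure zero, indexed by the leaves $i$ of the $\ell$-ary tree of depth $h$. Their characteristic functions add up to $1$ almost everywhere and depend continuously on $\xi$ in $L^1(\lambda)$.

Put $\GG_1=\ZZ/\ell$ and $\GG_h=(\GG_{h-1})^\ell\rtimes\ZZ/\ell$. Here $\ZZ/\ell$ permutes cyclically both the points $v_i$ and the factors $X_{h-1}$. The group $\GG_h$ acts freely on $X_h$. It also acts on the leaves, and $C_{\gamma i}(\gamma\xi)=C_i(\xi)$ for $\gamma\in\GG_h$.

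\begin{lemma}\label{lem_equal}
Let $\delta>0$. If $h$ is large enough and $\lambda(C_i(\xi))=\ell^{-h}$ for all $i$, then all the cones $C_i(\xi)$ are $\delta$-thin.
\end{lemma}
\begin{proof}
Every cut divides a cone into parts of equal measure. Consider one cut, made using $\pr$. Let $A$ be the intersection of $B$ with the cone being cut, and let $A',A''$ be two of its parts. If $M$ is the largest volume of a fiber of $\pr|_A$, the inequality of Rogers and Shephard \cite{RS} gives $M\vol(\pr A)\le\binom{n+1}{k}\vol A$. On the other hand $\vol A=\ell\vol A''\le\ell M\vol(\pr A'')$. Since $\pr A'$ and $\pr A''$ overlap in measure zero,
\[\vol(\pr A')\le\Big(1-\frac1{2^{n+1}\ell}\Big)\vol(\pr A).\]
So the volumes of all $k$-dimensional coordinate projections of $C_i(\xi)\cap B$ tend to $0$ uniformly as $h\to\infty$.

Suppose the lemma is false. Then a sequence of such sets $C_i(\xi)\cap B$, with $h\to\infty$ and $C_i(\xi)$ not $\delta$-thin, has a Hausdorff limit. The limit is a convex set containing $0$ whose coordinate projections have volume zero. It cannot contain $k$ linearly independent vectors, since they would have a non-zero $k\times k$ minor. Hence it lies in a subspace of dimension $k-1=q+2$, a contradiction.
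\end{proof}

\subsection{An Euler class}
Here and in section \ref{sec_balanced}, homology and cohomology have coefficients in $\FF_\ell$. Let $W_h$ be the representation of $\GG_h$ on the real functions on the leaves with sum zero. Let $\zeta_h$ be the vector bundle over $Y_h=X_h/\GG_h$ associated with $(W_h)^{k-1}$. It is $\FF_\ell$-orientable, because $\GG_h$ has odd order when $\ell$ is odd.

\begin{lemma}\label{lem_euler}
The Euler class $e_h$ of $\zeta_h$ is not zero.
\end{lemma}
\begin{proof}
Let $h=1$ and $r=(k-1)(\ell-1)$. Since $W_1$ has no trivial summand, the Euler class of $(W_1)^{k-1}$ in the group cohomology $H^r(\ZZ/\ell)$ is a non-zero multiple of a power of the polynomial generator. It is known that the natural map $H^j(\ZZ/\ell)\to H^j(Y_1)$ is injective for $j\le r$ (\cite[Theorem 8.2]{Co}; in this form see \cite{BLZ}; for $\ell=2$ one has $Y_1\simeq\RR P^{k-1}$). Hence $e_1\ne0$.

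Suppose $e_{h-1}\ne0$, and let $s$ be its degree. The space $Y_h$ fibers over $Y_1$ with fiber $(Y_{h-1})^\ell$. From $W_h=W_1\oplus(W_{h-1})^\ell$ we get $e_h=e_1\cup f$, where $f$ restricts to $e_{h-1}\times\dots\times e_{h-1}$ on a fiber.

Restrict everything to the subbundle with fiber $S^\ell$, where $S$ is the $s$-skeleton of a triangulation of $Y_{h-1}$. There is $z\in H_s(S)$ with $\langle e_{h-1},z\rangle=1$. In the Serre spectral sequence, $e_h$ is represented by the permanent cycle
\begin{equation}\label{f_E2}
e_1\cdot(e_{h-1}\times\dots\times e_{h-1})\in E_2^{r,\ell s}=H^r\big(Y_1;\mathcal H^{\ell s}(S^\ell)\big).
\end{equation}
The class $z\times\dots\times z$ is invariant under cyclic permutation, as $(-1)^{s(\ell-1)}=1$ in $\FF_\ell$. Evaluation on it maps the local system in (\ref{f_E2}) to the constant system $\FF_\ell$, and sends our class to $\pm e_1$. So (\ref{f_E2}) is not zero. No non-zero differential ends in the row $\ell s$, because the fiber has dimension $\ell s$. Therefore $e_h\ne0$.
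\end{proof}

\section{The balanced position of a link}\label{sec_balanced}
\begin{theorem}\label{thm_balanced}
Let $(K_1,K_2)$ be a link in $\Sp^n$ with non-zero linking number. Then there is a M\"obius transformation $g$ such that $g(K_1)$ is $p$-balanced and $g(K_2)$ is $q$-balanced.
\end{theorem}
\begin{proof}
Let $F$ be as in Lemma \ref{lem_F}, and let $\ell$ be a prime not dividing the linking number. In this proof a prime mark denotes an object of sections \ref{sec_centers} and \ref{sec_partitions} with $p$ and $q$ exchanged.

\smallskip
(1) {\em Finite partitions.} Fix $\eps>0$. Take $c$ and $\delta$ from Proposition \ref{prop_selection}, and then $h$ from Lemma \ref{lem_equal}. For $\xi\in X_h$ put
\[x_i(\xi)=\min\{1,\ell^h\lambda(C_i(\xi))\}\;c\big(\lambda_{C_i(\xi)}\big),\]
understood as $0$ when $\lambda(C_i(\xi))=0$. This is a continuous map to the interior of $B$. Hence
\[\Phi(\xi,o)=\Big(\lambda(C_i(\xi))-\ell^{-h},\ F_1\big(g_o(x_i(\xi))\big)\Big)_i\]
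is continuous on $X_h\times B$. It is $\GG_h$-equivariant, the action on $B$ being trivial. By splitting off the mean over $i$, we regard it as a map to $(W_h)^{q+2}\oplus\RR^{q+1}$. When $|o|=1$, its component in $\RR^{q+1}$ is $F_1(o)$, by (\ref{f_g}). Define $\Phi'$ on $X'_{h'}\times B$ in the same way, using $F_2$.

We claim that $\Phi(\xi,o)=0$ and $\Phi'(\xi',o)=0$ for some $(\xi,\xi',o)$. Put $Y=Y_h\times Y'_{h'}$. The pair $(\Phi,\Phi')$ is a section of the bundle $(\zeta_h\times\zeta'_{h'})\oplus\RR^{n+1}$ over $Y\times B$. On $Y\times\Sp^n$ its last component is $F(o)\ne0$. So it pulls the Thom class back to an element of $H^*(Y\times B,Y\times\Sp^n)$, and this element vanishes if the section has no zero. The linear homotopy to the section $(0,F(o))$ has no zero over $Y\times\Sp^n$. Hence the element equals
\[\pm\lk(K_1,K_2)\;e_h\times e'_{h'}\times\iota,\]
where $\iota$ generates $H^{n+1}(B,\Sp^n)$. It is not zero, by Lemma \ref{lem_euler} and the choice of $\ell$. This proves the claim.

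\smallskip
(2) {\em Passage to the limit.} Let $(\xi,\xi',o_\eps)$ be such a zero. Let $\Pi_\eps$ be the probability measure on $\PP\times B$ giving mass $\ell^{-h}$ to each $(\lambda_{C_i(\xi)},x_i(\xi))$. The cones have equal measure, so
\begin{equation}\label{f_bary}
\int\mu\;d\Pi_\eps(\mu,x)=\lambda.
\end{equation}
They are $\delta$-thin, so the support of $\Pi_\eps$ lies within $\eps$ of $\mathcal Z$. On this support $F_1(g_{o_\eps}(x))=0$. Define $\Pi'_\eps$ similarly. Along a sequence $\eps\to0$ we have $o_\eps\to o\in B$, $\Pi_\eps\to\Pi$ and $\Pi'_\eps\to\Pi'$. The measure $\Pi$ satisfies (\ref{f_bary}) and is supported in $\mathcal Z$. Each point $(\mu,x)$ of its support is a limit of points of the supports of the $\Pi_\eps$. By continuity,
\begin{equation}\label{f_alt}
\text{either }\ |o|=1\text{ and }x=-o,\qquad\text{or }\ F_1(g_o(x))=0.
\end{equation}
The same holds for $\Pi'$ and $F_2$.

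Suppose $|o|=1$. The components are disjoint, so we may assume by symmetry that $o\notin K_1$. For $x\ne-o$ we then have $F_1(g_o(x))=F_1(o)\ne0$, and (\ref{f_alt}) forces $x=-o$ on the support of $\Pi$. By Lemma \ref{lem_center} (2) and (\ref{f_bary}), $\lambda$ is concentrated on a hemisphere, which is absurd.

Hence $|o|<1$. Put $g=g_o^{-1}$. For $(\mu,x)$ in the support of $\Pi$ we have $|x|=1$, so (\ref{f_alt}) says that $x\in g(K_1)$. Then $\mu\in\mathcal N_p(g(K_1))$ by Lemma \ref{lem_center} (3). By (\ref{f_bary}), $\lambda\in\mathcal N_p(g(K_1))$. In the same way $\lambda\in\mathcal N_q(g(K_2))$.
\end{proof}

We say that the link $(g(K_1),g(K_2))$ is in {\em balanced position}.

\section{Needles and the conformal capacity}\label{sec_capacity}
In this section $p=q=1$, so that needles have density proportional to $\sin2t$. We shall divide the energy of a function between the needles from $K_1$ and those from $K_2$, in a proportion that depends on the value of the function.

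\subsection{An inequality on a needle}
Put
\[\varpi=\int_0^{\pi/2}\frac{dt}{\sqrt{\sin2t}}=\frac{\Gamma(\frac14)^2}{2\sqrt{2\pi}}.\]
Let $\Psi:[0,\varpi]\to[0,\frac\pi2]$ be the inverse of $\psi\mapsto\int_0^\psi(\sin2t)^{-1/2}dt$. It is of class $C^1$, with $\Psi'=\sqrt{\sin2\Psi}$ and $\Psi(\varpi-w)=\frac\pi2-\Psi(w)$. Define
\[a(\psi)=\cos^4\psi\,(1+2\sin^2\psi),\qquad G(\psi)=3\int_0^\psi(\sin2t)^{3/2}\,dt.\]
We have $a'(\psi)=-\frac32\sin^32\psi$, and
\begin{equation}\label{f_sym}
a(\psi)+a(\tfrac\pi2-\psi)=1,\qquad G(\psi)+G(\tfrac\pi2-\psi)=G(\tfrac\pi2)=\varpi.
\end{equation}
The last equality holds because $(\sin2t)^{-1/2}-3(\sin2t)^{3/2}$ is the derivative of $\cos2t\,\sqrt{\sin2t}$.

\begin{lemma}\label{lem_1d}
Let $0<T\le\frac\pi2$, let $w:[0,T]\to[0,\varpi]$ be Lipschitz with $w(0)=0$, and put $\psi=\Psi(w)$. Then
\[\int_0^T\big(a(\psi)\,|w'|^3-G(\psi)\big)\sin2t\;dt\ge0.\]
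\end{lemma}
\begin{proof}
The substitution $\sin t=\sin T\sin\tau$, $0\le\tau\le\frac\pi2$, satisfies $0\le dt/d\tau\le1$ and $\sin2t\,dt=\sin^2T\,\sin2\tau\,d\tau$. So we may assume $T=\frac\pi2$. Replacing $w(t)$ by $\max_{[0,t]}w$ does not decrease $G(\psi)$, and almost everywhere it does not increase $a(\psi)|w'|^3$. So we may also assume $w'\ge0$.

Put $\sigma=\sin2\psi$ and
\[R(t)=G(\psi)\cos^2t+\sigma^{3/2}\,\frac{\cos^3t}{2\sin t}.\]
This function is locally Lipschitz on $(0,\frac\pi2]$ and vanishes at $\frac\pi2$. It tends to $0$ as $t\to0$, since $\psi=O(t)$. It is therefore enough to prove that, almost everywhere,
\begin{equation}\label{f_calib}
R'+G(\psi)\sin2t\le A\,w'^3,\qquad\text{where }A=a(\psi)\sin2t.
\end{equation}
Since $\psi'=\sigma^{1/2}w'$, the left side equals $3Pw'-2Q$, where
\[P=\sigma^2\cos^2t+\sigma\cos2\psi\,\frac{\cos^3t}{2\sin t},\qquad
Q=\sigma^{3/2}\,\frac{\cos^2t\,(1+2\sin^2t)}{4\sin^2t}.\]
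By the inequality of arithmetic and geometric means, $Aw'^3+2Q\ge3(AQ^2)^{1/3}w'$. So (\ref{f_calib}) follows if $P\le(AQ^2)^{1/3}$.

This is clear when $\sigma=0$. Otherwise put $x=\tan\psi$, $y=\tan t$ and $M=\sigma\cos^2\psi\,\cos^3t/(2\sin t)$. Using $1+2\sin^2\theta=\cos^2\theta\,(1+3\tan^2\theta)$, we find
\[P=M\,(1-x^2+4xy),\qquad AQ^2=M^3(1+3x^2)(1+3y^2)^2.\]
Finally,
\[1-x^2+4xy\le1+3x^{2/3}y^{4/3}\le(1+3x^2)^{1/3}(1+3y^2)^{2/3}.\]
The first step is again the inequality of the means, and the second is H\"older's inequality.
\end{proof}

For a continuous function $w:\Sp^3\to[0,\varpi]$ of class $W^{1,3}$, put $\psi=\Psi(w)$ and
\[J(w)=\int_{\Sp^3}\big(a(\psi)\,|\nabla w|^3-G(\psi)\big)\,d\lambda.\]

\begin{corollary}\label{cor_J}
If $w$ vanishes on a $1$-balanced set, then $J(w)\ge0$.
\end{corollary}
\begin{proof}
Suppose $w$ is smooth. Along a needle $|w'|\le|\nabla w|$. So, by Lemma \ref{lem_1d}, the integrand has non-negative integral against each needle from the given set; for a needle of length $0$ this holds because $G(0)=0$. The measure $\lambda$ is an average of these needles. In general, mollifications of $\max(w-\eps,0)$ vanish on the set and approximate $w$ both uniformly and in $W^{1,3}$.
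\end{proof}

\subsection{The least capacity of a link}
\begin{theorem}\label{thm_main}
Let $K_1$ and $K_2$ be disjoint Jordan curves in $\Sp^3$ with non-zero linking number. Then
\[\capa(K_1,K_2)\ge\frac{2\pi^2}{\varpi^2}=\frac{16\pi^3}{\Gamma(\frac14)^4}.\]
Equality holds if and only if $(K_1,K_2)$ is a M\"obius image of the Hopf link.
\end{theorem}
\begin{proof}
(1) {\em The inequality.} By Theorem \ref{thm_balanced} we may assume that the link is in balanced position. Let $u$ be as in the definition of the capacity, and put $w=\varpi u$. Then $w$ vanishes on $K_1$ and $\varpi-w$ vanishes on $K_2$. By Corollary \ref{cor_J} and (\ref{f_sym}),
\begin{equation}\label{f_sum}
0\le J(w)+J(\varpi-w)=\int|\nabla w|^3\,d\lambda-\varpi.
\end{equation}
Since $\Sp^3$ has volume $2\pi^2$, this is the required inequality.

\smallskip
(2) {\em The Hopf link.} Define $w$ by $\Psi(w)=\psi=d(\cdot,K_1)$. Then $|\nabla w|=(\sin2\psi)^{-1/2}$, and the image of $\lambda$ under $\psi$ is $\sin2\psi\,d\psi$. Hence $\int|\nabla w|^3d\lambda=\varpi$. Truncating and mollifying $w/\varpi$ shows that equality holds.

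\smallskip
(3) {\em Uniqueness.} Suppose equality holds for a link in balanced position. Its complement $\Omega$ is connected, by Alexander duality. We use the following standard facts. Since $K_1$ and $K_2$ are non-degenerate continua, the capacity is attained by a function $u\in C^0(\Sp^3)\cap W^{1,3}(\Sp^3)$ equal to $0$ on $K_1$ and to $1$ on $K_2$ \cite{Ge}. In $\Omega$ it is a weak solution of $\operatorname{div}(|\nabla u|\nabla u)=0$, it satisfies $0<u<1$ \cite{HKM}, it is of class $C^1$ \cite{Le}, and it is smooth where $\nabla u\ne0$.

Put $w=\varpi u$ and $\psi=\Psi(w)$. By (\ref{f_sum}) we have $J(w)=0$. By Corollary \ref{cor_J}, $w$ therefore minimizes $J$ under small perturbations by $\varphi\in C_c^\infty(\Omega)$. With $\tilde a=a\circ\Psi$ and $\tilde G=G\circ\Psi$, this gives
\[\int\Big(3\tilde a(w)|\nabla w|\,\nabla w\cdot\nabla\varphi+\big(\tilde a'(w)|\nabla w|^3-\tilde G'(w)\big)\varphi\Big)d\lambda=0.\]
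Testing $\operatorname{div}(|\nabla w|\nabla w)=0$ with $\tilde a(w)\varphi$ shows that the first term has the same integral as $-3\tilde a'(w)|\nabla w|^3\varphi$. Hence $-2a'(\psi)|\nabla w|^3=G'(\psi)$ in $\Omega$. This says that $|\nabla w|=(\sin2\psi)^{-1/2}$, that is, $|\nabla\psi|=1$.

Thus $\psi$ is smooth in $\Omega$, and the equation for $w$ becomes $\Delta\psi=2\cot2\psi$. Bochner's formula gives
\[|\nabla^2\psi|^2=-\nabla\psi\cdot\nabla\Delta\psi-2=\frac4{\sin^22\psi}-2.\]
So the compact surface $\{\psi=\frac\pi4\}$ has principal curvatures $1$ and $-1$. Each of its components is then a Clifford torus \cite{CCK}; choose one. The gradient lines of $\psi$ through it are its normal geodesics. They stay in $\Omega$ for a time $\frac\pi4$ in both directions, since $\psi:\Omega\to(0,\frac\pi2)$ is proper. Their end points fill the two core circles of the torus, on which $\psi=0$ and $\psi=\frac\pi2$ by continuity. So the Jordan curves $K_1$ and $K_2$ contain these circles, and hence coincide with them.
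\end{proof}

\begin{remark}
The capacity increases with the sets. The inequality therefore holds for any two disjoint compact sets that contain Jordan curves with non-zero linking number, for instance for two solid tori with such cores.
\end{remark}

\section{Integral geometry of the spheres meeting a link}\label{sec_spheres}
We return to arbitrary $p,q\ge1$. The oriented $(n-1)$-spheres of $\Sp^n$ form the de Sitter space $\Lambda^{n+1}$ in the Minkowski space $\RR^{n+2}_1$ (see \cite{LO1,LO2}). The sphere with center $\omega$ and radius $r$ corresponds to $(\cot r,\,\omega/\sin r)$. The M\"obius invariant volume element is
\[\frac{dr\,d\vol(\omega)}{\sin^{n+1}r}.\]
Up to a null set, the unoriented spheres are parametrized by $\omega\in\Sp^n$ and $0<r<\frac\pi2$.

\begin{definition}
For a link $(K_1,K_2)$, let $m(K_1,K_2)$ be the volume of the set of unoriented spheres that meet both $K_1$ and $K_2$, counted without multiplicity.
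\end{definition}

\begin{theorem}\label{thm_spheres}
Among the links of a $p$-sphere and a $q$-sphere in $\Sp^n$ with non-zero linking number, $m$ is minimized exactly by the M\"obius images of the Hopf link. In $\Sp^3$ the minimum is $4\pi^2/3$.
\end{theorem}
\begin{proof}
(1) {\em The inequality.} Put the link in balanced position. Every point of $\Sp^n$ is then within $\frac\pi2$ of $K_i$. Applying this to $-\omega$, we see that $K_i$ has a point at distance at least $\frac\pi2$ from any given $\omega$. As $K_i$ is connected, the sphere with center $\omega$ and radius $r<\frac\pi2$ meets $K_i$ if and only if $\omega$ lies in the closed $r$-neighborhood $N_r(K_i)$. Hence
\[m(K_1,K_2)=\vol(\Sp^n)\int_0^{\pi/2}\lambda\big(N_r(K_1)\cap N_r(K_2)\big)\,\frac{dr}{\sin^{n+1}r}.\]
Put $\theta(r)=\int_0^r\cos^pt\,\sin^qt\,dt\Big/\!\int_0^{\pi/2}\cos^pt\,\sin^qt\,dt$. Within distance $r$ of its initial point, a $p$-needle has mass at least $\theta(r)$, and a $q$-needle has mass at least $1-\theta(\frac\pi2-r)$. These numbers are thus lower bounds for $\lambda(N_r(K_1))$ and $\lambda(N_r(K_2))$. It follows that
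\begin{equation}\label{f_tubes}
\lambda\big(N_r(K_1)\cap N_r(K_2)\big)\ge\max\big\{\theta(r)-\theta(\tfrac\pi2-r),\,0\big\}.
\end{equation}
For the Hopf link $d(\cdot,K_1)+d(\cdot,K_2)=\frac\pi2$, so (\ref{f_tubes}) is an equality for all $r$. When $n=3$ we have $\theta(r)=\sin^2r$, and the minimum is
\[2\pi^2\int_{\pi/4}^{\pi/2}\frac{\sin^2r-\cos^2r}{\sin^4r}\,dr=\frac{4\pi^2}3.\]

(2) {\em Uniqueness.} If the minimum is attained, the left side of (\ref{f_tubes}) vanishes for almost every $r<\frac\pi4$. So $d(K_1,K_2)\ge\frac\pi2$, that is, $x\cdot y\le0$ for all $x\in K_1$ and $y\in K_2$.

The linking number is, up to sign, the intersection number in $B$ of the cones over $K_1$ and $K_2$. Equivalently, it is the degree of the map from the join $K_1*K_2$ to $\Sp^n$ that sends $[x,y,s]$ to the direction of $(1-s)x-sy$. This map is therefore onto. Given $x_0\in K_1$, we can write $-x_0=\alpha x-\beta y$ with $x\in K_1$, $y\in K_2$ and $\alpha,\beta\ge0$. Then
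\[|x_0+\alpha x|^2=\beta\,(x_0+\alpha x)\cdot y\le0,\]
so $-x_0=x\in K_1$. Thus $K_1=-K_1$, and $K_1$ is orthogonal to $K_2$. By invariance of domain, their linear spans have dimensions exactly $p+1$ and $q+1$, and $K_1$ and $K_2$ fill the unit spheres of these spans.
\end{proof}

Background on conformal capacity can be found in \cite{GMP} and \cite{HKM}, and on the integral geometry of spheres in \cite{LO1}.

\end{document}
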